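\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2_{\mathbb{C}}}
\newcommand{\PP}{\mathbb{P}^2_{\mathbb{C}}}
\newcommand{\LCG}{\Lambda_{CG}}
\newcommand{\OK}{\Omega_{Kul}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Degenerate surface groups in the complex hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct discrete subgroups of $PU(1,2)$, isomorphic to closed surface groups or to free groups of finite rank, which are purely loxodromic and geometrically infinite. Their limit sets are proper subsets of the sphere, so they disprove a conjecture of Apanasov. The same construction shows that the finiteness theorems of Ahlfors and Sullivan fail for complex hyperbolic groups acting on $\PP$: a discrete closed surface group can have infinitely many cusps, and the quotient of its Kulkarni region can have infinitely many components.
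\end{abstract}

\maketitle

\section*{Introduction}

Two facts shape the theory of finitely generated Kleinian groups. The quotient of the region of discontinuity has finite type and there are finitely many cusps \cite{Ah,Su}. Nevertheless the group can be geometrically infinite, as Bers' degenerate surface groups show \cite{Be}. For a discrete subgroup of $PU(1,n)$, the region of discontinuity in projective space is determined by the limit set in the sphere \cite{Na,CS,CLL}, and one wants to know what becomes of these two facts. The essential case is $n=2$, since for $n\geq 3$ the classical groups sit in $PO(1,3)\subset PU(1,n)$. Our main result is that degenerate groups exist in this dimension.

\begin{theorem}\label{t:main}
There are discrete subgroups $F$ and $S$ of $PU(1,2)$, with $F$ free of finite rank and $S$ isomorphic to the fundamental group of a closed orientable surface, such that each of them
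\begin{enumerate}
\item is geometrically infinite,
\item has only loxodromic elements besides the identity, and
\item has a Chen--Greenberg limit set different from $\partial\HH$.
\end{enumerate}
The group $F$ is contained in an arithmetic lattice.
\end{theorem}

The finiteness theorems, in contrast, do not survive.

\begin{theorem}\label{t:ahlfors}
There are discrete subgroups $K$ and $S'$ of $PU(1,2)$, with $K$ free of rank $25$ and $S'$ isomorphic to the fundamental group of a closed orientable surface, such that for $\Gamma=K$ and for $\Gamma=S'$:
\begin{enumerate}
\item the quotient $\OK(\Gamma)/\Gamma$ of the Kulkarni region has infinitely many connected components;
\item $\Gamma$ has infinitely many conjugacy classes of maximal parabolic subgroups.
\end{enumerate}
Furthermore, the $3$-manifold at infinity of $\HH/K$ has a component with infinitely many ends.
\end{theorem}

In 1997 Apanasov conjectured that a finitely generated discrete subgroup of $PU(1,2)$ whose limit set is not the whole sphere is geometrically finite \cite[Conjecture 4.12]{Ap}. Theorem \ref{t:main} shows that this is false even for surface groups. To our knowledge, the finitely generated geometrically infinite subgroups of $PU(1,2)$ found before all come from normal subgroups of lattices. The first are due to Kapovich \cite{K98}; they are not finitely presented and their limit set is the whole sphere. See \cite{K19,PP} for the state of the subject and for its open problems on surface groups. In real hyperbolic $4$-space, the failure of the finiteness theorems goes back to Kapovich and Potyagailo \cite{KP,K95}.

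As in those papers, our free groups are kernels of homomorphisms to $\Z$. The difficulty is to find a discrete free-by-cyclic group in $PU(1,2)$. We obtain one from complex reflections indexed by a $6$-valent graph in the Heisenberg group. To fiber it we use the Morse theory of Bestvina and Brady \cite{BB}, with a coloring in the manner of Jankiewicz, Norin and Wise \cite{JNW}. We then close up the free group to a surface group with a necklace of small reflections along a Legendrian knot. This step is inspired by \cite{GLT,GKL}. Discrete groups generated by a cycle of commuting complex reflections appear in \cite{Gr}. All the computations below can be checked by hand. We do not estimate the genus of the surfaces, and we do not know whether our groups are limits of convex cocompact ones.

Section \ref{s:prelim} fixes notation and states the results we quote. Section \ref{s:graph} describes the graph and its reflections. Section \ref{s:pp} contains a ping-pong lemma, which identifies the group they generate. In Section \ref{s:fiber} this group is shown to be virtually free-by-cyclic, and in Section \ref{s:necklace} we attach the necklace. Theorem \ref{t:main} is proved in Section \ref{s:main}, and Theorem \ref{t:ahlfors} in Section \ref{s:kul}.

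\section{Preliminaries}\label{s:prelim}

\subsection{Complex Hyperbolic Groups}
Give $\C^3$ the Hermitian form
\[
\langle v,w\rangle=v_1\bar w_3+v_2\bar w_2+v_3\bar w_1 .
\]
The negative lines form the ball $\HH\subset\PP$. The \emph{reflection} in a positive vector $n$ is the involution $v\mapsto v-2\langle v,n\rangle n/\langle n,n\rangle$. Reflections in orthogonal vectors commute.

For a discrete group $\Gamma\subset PU(1,2)$, the Chen--Greenberg limit set $\LCG(\Gamma)$ is the set of accumulation points of an orbit in the ball. We put $\Omega(\Gamma)=\partial\HH\setminus\LCG(\Gamma)$. We use the following standard facts, see \cite{Bo,K19}.

The group $\Gamma$ acts properly discontinuously on $\HH\cup\Omega(\Gamma)$. If $\Gamma$ is non-elementary, every orbit in $\LCG(\Gamma)$ is dense there, and subgroups of finite index and infinite normal subgroups have the same limit set as $\Gamma$. A torsion-free group is \emph{geometrically finite} if the unit neighborhood of its convex core has finite volume. If there are no parabolic elements, this holds if and only if the convex core is compact. It is then also equivalent to $\Gamma$ being finitely generated with quasi-isometrically embedded orbits.

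Finally, $PU(1,2)$ has the \emph{convergence property}: if $g_j(o)\to\xi\in\partial\HH$ for some $o\in\HH$, then a subsequence of $(g_j)$ tends to $\xi$ locally uniformly on the complement of one point of the sphere.

\subsection{The Kulkarni Region}
For $p\in\partial\HH$, the projective line $p^\bot$ is tangent to the sphere at $p$. All we need to know about Kulkarni's region of discontinuity \cite{CNS} is the following.

\begin{theorem}[See \cite{Na,CLL}]\label{t:kul}
If $\Gamma\subset PU(1,2)$ is discrete and non-elementary, then
\[
\OK(\Gamma)=\PP\setminus\bigcup_{p\in\LCG(\Gamma)}p^\bot .
\]
\end{theorem}

\subsection{Heisenberg Coordinates}
Put $\infty=[e_1]$. We identify $\partial\HH\setminus\{\infty\}$ with $\mathcal N=\C\times\R$ by sending $x=(z,t)$ to the class of
\[
\hat x=(-|z|^2+it,\ \sqrt2\,z,\ 1).
\]
The product $(z,t)(z',t')=(z+z',\,t+t'+2\im(z\bar z'))$ makes $\mathcal N$ the Heisenberg group \cite{Go}. Left translations are affine maps of $\C\times\R$, induced by elements of $U(1,2)$ fixing $e_1$. The rotations $(z,t)\mapsto(uz,t)$, $|u|=1$, and the dilations $\delta_\varepsilon(z,t)=(\varepsilon z,\varepsilon^2t)$ also belong to $PU(1,2)$.

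For $x=(z,t)$ and $x'=(z',t')$ write
\[
x'^{-1}x=(\zeta,\nu)=\bigl(z-z',\ t-t'+2\im(z\bar z')\bigr).
\]
Then $\langle\hat x,\hat x'\rangle=-|\zeta|^2+i\nu$. We set
\[
Q(x,x')=|\langle\hat x,\hat x'\rangle|=\sqrt{|\zeta|^4+\nu^2},\qquad
\sigma(x,x')=\max\Bigl\{\frac{Q(x,x')}{2},\ \frac{|\nu|}{\sqrt2}\Bigr\}.
\]
The function $\sqrt Q$ is a distance, the Cygan metric. Its balls are convex subsets of $\C\times\R$. Let $D_r=\{y: Q(y,0)<r\}$.

\begin{lemma}\label{l:sigma}
For all $x,x',y\in\mathcal N$ we have $Q(y,x)+Q(y,x')\geq\sigma(x,x')$.
\end{lemma}

\begin{proof}
The triangle inequality gives $Q(x,x')\leq 2(Q(y,x)+Q(y,x'))$. For the other bound, translate so that $y=0$. Then
\[
|\nu|\leq (|t|+|z|^2)+(|t'|+|z'|^2)\leq\sqrt2\,\bigl(Q(0,x)+Q(0,x')\bigr).\qedhere
\]
\end{proof}

\subsection{Right-angled Coxeter Groups}
Let $\Theta$ be a simple graph without triangles, possibly infinite. The group $W(\Theta)$ has one generator of order two for each vertex, subject to the relations that adjacent generators commute. Word length is denoted by $|w|$.

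\begin{definition}
A \emph{cell} is a vertex or an edge of $\Theta$. We use the same letter for a cell and for the product of its generators. A pair of cells $(c,c')$ is \emph{admissible} if $c$ and $c'$ are disjoint and, in case $c$ is a vertex, $c$ is adjacent to no vertex of $c'$. A sequence of cells is admissible if all its consecutive pairs are.
\end{definition}

\begin{lemma}\label{l:normal}
Every $w\neq1$ in $W(\Theta)$ is the product $c_1\cdots c_k$ of an admissible sequence.
\end{lemma}

\begin{proof}
Among the expressions of $w$ as a product of cells with $|w|$ letters in total, choose one for which $(|c_1|,|c_2|,\dots)$ is lexicographically largest. Consecutive cells are disjoint, since a common letter would cancel. If $c_i$ were a vertex adjacent to a letter of $c_{i+1}$, we could move that letter into $c_i$.
\end{proof}

The \emph{Davis complex} $X(\Theta)$ has vertex set $W(\Theta)$, an edge $\{w,ws\}$ for each generator $s$, and a square $\{w,ws,wss',ws'\}$ for each adjacent pair $s,s'$. It is a CAT(0) square complex whose vertex links are copies of $\Theta$, see \cite{Da}. If a group $R$ acts on $\Theta$, then $W(\Theta)\rtimes R$ acts on $X(\Theta)$, and the vertex stabilizers are the conjugates of $R$. By \cite{Br}, every automorphism of $X(\Theta)$ either fixes a point or translates along an axis.

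\subsection{Free-by-cyclic Groups}
Let $X$ be a square complex. Let $\mu:X\to\R$ be affine on cells, integer valued on vertices, and non-constant on each edge. The ascending (resp.\ descending) link of a vertex is its link in the union of the cells on which $\mu$ attains its minimum (resp.\ maximum) at that vertex.

\begin{theorem}[See {\cite[Section 2]{BB}}]\label{t:morse}
If all ascending and descending links are contractible, then the inclusion of each level set of $\mu$ in $X$ is a homotopy equivalence.
\end{theorem}

\begin{theorem}[See \cite{BNS,FH,Bi}]\label{t:open}
Let $\mu,\lambda:G_0\to\Z$ be homomorphisms, with $\mu\neq0$ and $\ker\mu$ free of finite rank. Then $\ker(N\mu+\lambda)$ is free of finite rank for all large integers $N$.
\end{theorem}

Indeed, the kernel is finitely generated because the Bieri--Neumann--Strebel invariant is open \cite{BNS}. It is finitely presented because free-by-cyclic groups are coherent \cite{FH}. A finitely presented normal subgroup of infinite index in a finitely generated group of cohomological dimension at most two is free \cite{Bi}.

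\section{A graph of reflections}\label{s:graph}

Let $\omega=e^{i\pi/3}$. The graph $\mathcal H$ has as vertices the elements of the subgroup
\[
\{(z,\sqrt3\,k): z\in\Z[\omega],\ k\in\Z\}\subset\mathcal N,
\]
and a vertex $x$ is joined to the six vertices $x\,(\omega^j,0)$. The projection to $\C$ makes $\mathcal H$ an infinite cyclic cover of the triangular lattice. Along the lift of a simple cycle enclosing $a$ triangles, $k$ changes by $\pm a$. The parity of $k+|z|^2$ changes along every edge, so $\mathcal H$ is bipartite and has no triangles.

To a vertex $x$ we attach the vector $n_x=\hat x+\frac12e_1$ and the reflection $s_x$ in $n_x$. Since
\[
\langle n_x,n_{x'}\rangle=1-|\zeta|^2+i\nu,
\]
these are unit vectors, and adjacent vertices give commuting reflections. Thus each cell $c$ of $\mathcal H$ defines an involution in $U(1,2)$. For the vertex $0$, and for an edge placed with endpoints $(\pm\frac12,0)$, these involutions are respectively
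\begin{equation}\label{e:inv}
v\mapsto\bigl(-\tfrac12v_3,\ v_2,\ -2v_1\bigr),\qquad
v\mapsto\bigl(-\tfrac14v_3,\ -v_2,\ -4v_1\bigr).
\end{equation}

The \emph{center} $p_c$ of a cell is the vertex itself, or the midpoint in $\C\times\R$ of the edge. By \eqref{e:inv}, $c$ exchanges $p_c$ and $\infty$, and
\[
Q(cy,p_c)\,Q(y,p_c)=\rho_c\beta_c,\qquad\text{where }
(\rho_c,\beta_c)=
\begin{cases}
(7/20,\ 5/7)&\text{for a vertex,}\\
(1/4,\ 1/4)&\text{for an edge.}
\end{cases}
\]
Define
\[
U_c=\{y:Q(y,p_c)<\rho_c\},\qquad B_c=\{y:Q(y,p_c)\leq\beta_c\}.
\]
Then $U_c\subset B_c$, and $c$ maps $\partial\HH\setminus B_c$ onto $U_c$. We call two disjoint edges \emph{tangent} if $p_c^{-1}p_{c'}=(u,0)$ with $|u|=1$. In that case the closures of $U_c$ and $U_{c'}$ meet only at $p_c\,(u/2,0)$.

\begin{lemma}\label{l:sep}
Let $(c,c')$ be an admissible pair in $\mathcal H$. Then $U_{c'}\cap B_c=\emptyset$, and hence $c(U_{c'})\subset U_c$. Unless $c,c'$ are tangent edges, we have $Q(y,p_c)\geq\beta_c+\frac1{100}$ for all $y\in\overline{U}_{c'}$.
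\end{lemma}

\begin{proof}
The case of tangent edges is clear. In the other cases, by Lemma \ref{l:sigma}, it suffices to show that $\sigma=\sigma(p_c,p_{c'})$ is at least $\beta_c+\rho_{c'}+\frac1{100}$.

\emph{Two vertices.} They are distinct and not adjacent, so $|\nu|\geq\sqrt3$ or $|\zeta|^2\geq3$. Hence $\sigma\geq\sqrt{3/2}>1.22$, while $\frac57+\frac7{20}<1.07$.

\emph{A vertex and an edge.} We may assume that the edge joins $(0,0)$ to $(1,0)$. Let the vertex be $x=(z,\sqrt3\,k)$, with $\im z=b\sqrt3/2$. Its position relative to the center $(\frac12,0)$ is
\[
(\zeta,\nu)=\bigl(z-\tfrac12,\ \sqrt3\,(k+\tfrac b2)\bigr).
\]
If $|k+\frac b2|\geq1$, then $\sigma>1.22$. If $k+\frac b2=0$, then $b$ is even and $x$ is not an endpoint, so $|\zeta|^2\geq\frac94$ and $\sigma\geq\frac98$. If $|k+\frac b2|=\frac12$, then $b$ is odd and there are two possibilities.
\begin{itemize}
\item $|\zeta|^2\geq\frac74$. Then $\sigma\geq\sqrt{61}/8>0.976$.
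\item $|\zeta|^2=\frac34$. Then $z=\omega^{\pm1}$ and $k\in\{0,-b\}$, so $x$ is adjacent to $(0,0)$ or to $(1,0)$. Here $\sigma\geq\sqrt6/4>0.612$.
\end{itemize}
If $c$ is the edge, this suffices because $\frac14+\frac7{20}=0.6$. If $c$ is the vertex, admissibility excludes the last possibility, and $\frac57+\frac14<0.965$.

\emph{Two edges.} Now $\beta_c+\rho_{c'}=\frac12$. Averaging the formula above over the endpoints of $c'$ gives $2\zeta\in\Z[\omega]$ and $\nu\in\frac{\sqrt3}4\Z$. If $|\zeta|>1$, then $|\zeta|^2\geq\frac74$ and $\sigma\geq\frac78$. If $|\zeta|=1$ and $\nu\neq0$, then $\sigma\geq\sqrt{19}/8>0.54$. If $|\zeta|<1$, the projections of the two edges have a common vertex. The vertical translate of $c'$ that meets $c$ then has $|\nu|\leq\sqrt3/4$. Since $c'$ itself misses $c$, it has $|\nu|\geq3\sqrt3/4$, and $\sigma>0.9$.
\end{proof}

Let $P$ be the following part of the triangular lattice, with the vertex $5$ at the origin:
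\[
\begin{array}{ccccccc}
 &\mathbf{1}& &\mathbf{2}& &\mathbf{3}& \\[3pt]
4& &\mathbf{5}& &6& &7\\[3pt]
 &8& &\mathbf{9}& &10& \\[3pt]
 & &11& &12& &
\end{array}
\]
It has $24$ edges and $13$ triangles, has diameter $3$, and lies in $\{|z|\leq2\}$. Give the vertices $1,2,3,5,9$ the sign $+$, and the others the sign $-$.

Let $L\subset\mathcal H$ be the preimage of $P$. We divide its vertices into four classes $A_+,A_-,B_+,B_-$. The letter is $A$ or $B$ according as $k+|z|^2$ is even or odd, and the sign is that of $z$.

\begin{lemma}\label{l:trees}
For each choice of signs $\epsilon,\epsilon'$, the full subgraph of $L$ on $A_\epsilon\cup B_{\epsilon'}$ is a tree.
\end{lemma}

\begin{proof}
Sort the edges of $P$ by the signs of their endpoints:
\begin{center}
\begin{tabular}{ll}
$++$:& 1--2, 2--5, 5--1; 2--3, 5--9.\\
$--$:& 6--7, 7--10, 10--6; 10--12, 12--11, 11--8, 8--4.\\
$+-$:& 5--6, 6--9, 9--8, 8--5; 5--4, 4--1, 6--2, 6--3, 3--7, 9--10, 9--11, 9--12.
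\end{tabular}
\end{center}
Each row is a connected graph with exactly one cycle, listed before the semicolon. The first two graphs contain all the vertices of their sign, and their cycles are triangles. Their preimages in $L$ are therefore their universal covers. These are the subgraphs on $A_+\cup B_+$ and $A_-\cup B_-$.

The third graph contains all twelve vertices, and its cycle encloses two triangles. Its preimage is thus a union of two disjoint trees. That preimage is also the disjoint union of the subgraphs on $A_+\cup B_-$ and $A_-\cup B_+$, so these are the two trees.
\end{proof}

\section{The ping-pong lemma}\label{s:pp}

The next lemma will be applied twice, first to $L$ and later to the necklace.

\begin{lemma}\label{l:pp}
Let $R\subset PU(1,2)$ be a discrete group acting on a graph $\Theta$ without triangles, and let $W(\Theta)\rtimes R\to PU(1,2)$ be a homomorphism extending the inclusion of $R$. Suppose there are a non-empty $R$-invariant open set $O\subset\partial\HH$ and, for each cell $c$, a set $U_c=h_c(D_1)$ with $h_c\in PU(1,2)$, such that:
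\begin{enumerate}
\item[(a)] $U_c\cap O=\emptyset$ and $c(O)\subset U_c$;
\item[(b)] $c(U_{c'})\subset U_c$ for each admissible pair $(c,c')$;
\item[(c)] there are $l\geq1$ and $0<r<1$ such that $c_1\cdots c_l(U_{c_{l+1}})\subset h_{c_1}(D_r)$ for each admissible sequence $c_1,\dots,c_{l+1}$.
\end{enumerate}
Then the homomorphism is injective with discrete image, and $gO\cap O=\emptyset$ for $g\notin R$. Each element is loxodromic or has a positive power conjugate into $R$.
\end{lemma}

\begin{proof}
Let $g=wf$ with $w\neq1$ and $f\in R$. Write $w=c_1\cdots c_k$ as in Lemma \ref{l:normal}, and put $V_i=c_1\cdots c_{i-1}(U_{c_i})$. By (a) and (b),
\[
gO=wO\subset V_k\subset\dots\subset V_1=U_{c_1}.
\]
So $gO\cap O=\emptyset$, which gives injectivity and discreteness.

Let $\vol$ be the round measure on the sphere. We claim that there is $\theta<1$ such that $\vol(hD_r)\leq\theta\vol(hD_1)$ for every $h\in PU(1,2)$ with $hD_1\cap O=\emptyset$. In the unit ball model, the Jacobian of $h$ at a point $\xi$ of the sphere is $(1-|a|^2)^2/|1-\xi\cdot\bar a|^4$, where $a$ is the preimage of the center of the ball. Fix $r<r'<1$. The points $a$ stay a definite Euclidean distance away from $\overline D_{r'}$. Otherwise, by the convergence property, some $h^{-1}O$ would meet $D_1$. Hence the ratios of the values of the Jacobian on $D_{r'}$ are uniformly bounded. It follows that $\vol(h(D_{r'}\setminus D_r))$ is at least a fixed positive multiple of $\vol(hD_r)$, which proves the claim.

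Applying the claim to $h=c_1\cdots c_{i-1}h_{c_i}$ and using (c), we get $\vol(V_{i+l})\leq\theta\vol(V_i)$. Since $k\geq|w|/2$, the volume of $wO$ decays exponentially in $|w|$.

Now let $g$ be any element. If it fixes a point of $X(\Theta)$, then a positive power fixes a vertex and is conjugate into $R$. Otherwise $g^j=w_jf^j$ with $|w_j|$ growing at least linearly, so $\vol(g^jO)$ decays exponentially. The powers of an elliptic or parabolic element have matrices of polynomial growth, so their Jacobians decay at most polynomially. Hence $g$ is loxodromic.
\end{proof}

Let $T$ be the vertical translation $(z,t)\mapsto(z,t+2\sqrt3)$. It preserves $L$ and each of the four classes of vertices. From now on,
\[
W=W(L),\qquad G=\langle\, T,\ s_x\ (x\in L)\,\rangle\subset PU(1,2).
\]

\begin{proposition}\label{p:G}
The group $G$ has the following properties.
\begin{enumerate}
\item It is discrete and isomorphic to $W\rtimes\langle T\rangle$. The stabilizer of $\infty$ is $\langle T\rangle$.
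\item Each element is loxodromic or has a positive power conjugate in $G$ to a power of $T$.
\item For each full subgraph $L'\subset L$, the closure of $W(L')\infty$ is contained in $\{\infty\}\cup\bigcup_{c\subset L'}U_c$.
\item The set $\Omega(G)$ has a $G$-invariant component $\Omega_0$, which contains $\{|z|>3\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma \ref{l:pp} with $R=\langle T\rangle$ and $O=\{|z|>3\}$. Each $h_c$ is a dilation followed by a translation. Condition (a) holds because $O$ misses every $B_c$ with $c\subset L$, and (b) is Lemma \ref{l:sep}.

We check (c) with $l=4$. Let $c_1,\dots,c_5$ be admissible. Suppose first that some consecutive pair is not tangent, and let $(c_i,c_{i+1})$ be the first. By Lemma \ref{l:sep}, $c_i(U_{c_{i+1}})$ lies in a compact subset of $U_{c_i}$ depending only on $c_i$. The element $c_1\cdots c_{i-1}$ carries this to a compact subset of $U_{c_1}$. Modulo $T$ there are finitely many possibilities for $c_1,\dots,c_i$, so one value of $r$ serves for all of them.

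Suppose now that all four pairs are tangent. Again there are finitely many possibilities modulo $T$, so it suffices to show that $c_1c_2c_3c_4(y)\notin\partial U_{c_1}$ for $y\in\overline U_{c_5}$. Assume the contrary. An edge $c$ preserves $\partial U_c$. So, successively for $i=1,\dots,4$, the point $c_{i+1}\cdots c_4(y)$ is the point of contact of $\overline U_{c_i}$ and $\overline U_{c_{i+1}}$. By \eqref{e:inv}, an edge $c$ sends $p_c\,(u/2,0)$ to $p_c\,(-u/2,0)$ when $|u|=1$. Thus the five centers project to points of a line which follow each other at unit steps. This is impossible because $P$ has diameter $3$.

The lemma now gives (1) and (2), apart from the assertion about the stabilizer. That follows from $c(\infty)=p_c$, which shows that $c_1\cdots c_k(\infty)\in U_{c_1}$ for every admissible sequence.

To prove (3), it remains to consider a limit $\xi=\lim w_j\infty$ which is not in the orbit $W(L')\infty$. Write each $w_j$ as an admissible product of cells of $L'$. The family $(U_c)$ is locally finite in $\mathcal N$, so along a subsequence the first cell is a constant $c_1$. Repeat this with $c_1\xi=\lim c_1w_j\infty$, and so on. After five steps we find that $\xi$ is in the closure of $c_1c_2c_3c_4(U_{c_5})$. By (c), $\xi\in U_{c_1}$.

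Finally we prove (4). The group $G$ is non-elementary, since it contains the free product of the groups $\langle s_x\rangle$, $x\in A_+$. So $\LCG(G)$ is the closure of $W\infty$, and $\LCG(G)\setminus\{\infty\}$ is compact modulo $T$. By (3), for $r<1$ close to $1$ the compact convex sets $\{y:Q(y,p_c)\leq r\rho_c\}$, $c\subset L$, cover $\LCG(G)\setminus\{\infty\}$ and have the same nerve as the $U_c$. Let $V$ be their union.

By Lemma \ref{l:sep}, two of the $U_c$ can meet only if the cells are adjacent vertices, an edge and one of its endpoints, or edges with a common endpoint. As $L$ has no triangles, each simplex of the nerve lies in one of the following subcomplexes:
\begin{itemize}
\item the subcomplex $N_x$ spanned by a vertex $x$ and the edges at $x$;
\item the triangle spanned by an edge and its endpoints $x,x'$. This triangle belongs to the nerve, since the three balls contain the center of the edge.
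\end{itemize}
The balls of the edges at $x$ are convex and have $x$ on their boundary. So if some of them intersect, they also intersect inside $U_x$, and $N_x$ is a cone. Each triangle collapses from its free side $\{x,x'\}$. What remains is a locally finite union of finite cones, any two of which share at most a point.

Therefore the nerve has no compactly supported cohomology in degree two, and by the nerve theorem $H^2_c(V)=0$. By Alexander duality $\mathcal N\setminus V$ is connected. Let $\Omega_0$ be the component of $\Omega(G)$ containing it. It is invariant under $T$.

The point $q=(e^{i\pi/6}/\sqrt2,\,0)$ is fixed by $s_0$, and we claim that it lies in no $U_c$ with $c\subset\mathcal H$. Consider its position $(\zeta,\nu)$ relative to $p_c$. If $p_c$ lies over $1$ or $\omega$, then $|\nu|\geq\sqrt2/2$. Over $\frac12$ or $\frac\omega2$ we have $|\nu|\geq\sqrt2/4$, and over $\frac{1+\omega}2$ we have $|\nu|\geq\sqrt3/2$. All the other centers have $|\zeta|^2>0.4$. In every case $Q(q,p_c)>\frac7{20}$, as claimed. Hence, for each vertex $x\in L$, the reflection $s_x$ fixes the point $xq\in\Omega_0$ and so preserves $\Omega_0$.
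\end{proof}

\section{The fiber group}\label{s:fiber}

Define a homomorphism $\psi$ from $G$ to the isometry group of $\R^2$ by $\psi(T)=\mathrm{id}$ and
\[
\psi(s_x)(a,b)=
\begin{cases}
(\pm1-a,\ b)&\text{if }x\in A_\pm,\\
(a,\ \pm1-b)&\text{if }x\in B_\pm.
\end{cases}
\]
It is well defined by Proposition \ref{p:G}(1), since every edge of $L$ joins an $A$ to a $B$ and $T$ preserves the classes. Let $\mu(g)$ be the sum of the two coordinates of $\psi(g)(0,0)$. The elements $g$ for which $\psi(g)$ is a translation form a normal subgroup $G_0$ of index $4$, and $\mu:G_0\to2\Z$ is a surjective homomorphism.

\begin{definition}
The \emph{fiber group} is $K=\ker(\mu:G_0\to2\Z)$.
\end{definition}

Note that $K$ contains all the conjugates of $T$ in $G$.

\begin{theorem}\label{t:fiber}
The group $K$ is free of rank $25$.
\end{theorem}

\begin{proof}
View $\mu$ as a function on the vertex set $W$ of $X=X(L)$. It satisfies $\mu(g\cdot w)=\mu(g)+\mu(w)$ for $g\in G_0$. If $\psi(w)$ has linear part $\mathrm{diag}(\epsilon,\epsilon')$, then
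\[
\mu(ws_x)-\mu(w)=
\begin{cases}
\pm\epsilon&\text{if }x\in A_\pm,\\
\pm\epsilon'&\text{if }x\in B_\pm.
\end{cases}
\]
A generator of type $A$ does not change $\epsilon'$, and one of type $B$ does not change $\epsilon$. Hence $\mu$ extends affinely over every square.

The ascending link of $w$ is the full subgraph on $A_\epsilon\cup B_{\epsilon'}$, and the descending link is the one on $A_{-\epsilon}\cup B_{-\epsilon'}$. Both are trees by Lemma \ref{l:trees}. Since $X$ is contractible, Theorem \ref{t:morse} shows that the graph $\mu^{-1}(\frac12)$ is a tree.

An element of $G_0$ preserving an edge or a square of $X$ fixes its highest vertex. It is therefore trivial, because $\langle T\rangle$ acts freely on the cells of $L$. So $K$ acts freely on the tree $\mu^{-1}(\frac12)$.

It remains to count orbits. The graph $L/\langle T\rangle$ has $24$ vertices and $48$ edges. The group $G_0$ has four orbits of vertices in $X$, indexed by $(\epsilon,\epsilon')$, and thus $4\cdot48/4=48$ orbits of squares. A square spans an interval of heights of length two, so each of these orbits contains exactly one $K$-orbit crossing the level $\frac12$. The $K$-orbits of edges crossing that level correspond to the $G_0$-orbits of edges ascending from a vertex of even height, that is, from a vertex with $\epsilon=\epsilon'$. They are indexed by $A_+\cup B_+\cup A_-\cup B_-$ modulo $T$, so there are $24$. The rank of $K$ is $48-24+1=25$.
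\end{proof}

\section{The necklace group}\label{s:necklace}

We now show how to pass from a free group to a closed surface group.

\begin{proposition}\label{p:necklace}
Let $F\subset PU(1,2)$ be a discrete free group of finite rank at least two which preserves a component $\Omega_0$ of $\Omega(F)$. Then $F$ lies in a discrete group $\widehat F\subset PU(1,2)$ such that:
\begin{enumerate}
\item $\widehat F$ retracts onto $F$ and contains the fundamental group of a closed orientable hyperbolic surface with finite index;
\item there is a compact set $C\subset\Omega(F)$ such that $\Omega(F)\setminus FC$ is non-empty and contained in $\Omega(\widehat F)$;
\item each element of $\widehat F$ is loxodromic or has a positive power conjugate into $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a knot.} Identify $F$ with the fundamental group of a compact surface $\Sigma$, not necessarily orientable, with one boundary component. Let $b\in F$ represent the boundary. The contact manifold $\Omega_0/F$ has a loop representing $b$, because $\Omega_0$ is connected. Every loop in a contact $3$-manifold is homotopic to a Legendrian knot \cite[Theorem 3.3.1]{Ge}. We thus obtain a smooth Legendrian curve $\gamma:\R\to\Omega_0$, with $\gamma(a+1)=b\gamma(a)$, which induces an embedding of $\R/\Z$ in $\Omega_0/F$.

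Choose a thin closed tubular neighborhood of this knot. Its preimage has the form $FC$ with $C$ compact. Put $O=\Omega(F)\setminus FC$.

\emph{Step 2: rescaling.} Let $\tau^a=\exp(a\xi)$ be the left translation by $(a,0)$, for $a\in\R$. The group $PU(1,2)$ acts transitively, with connected stabilizers, on the non-zero vectors tangent to the contact planes. So there is a smooth map $g:\R\to PU(1,2)$, with $g(a+1)=b\,g(a)$, such that $g(a)$ carries the point $0$ to $\gamma(a)$ and the vector $\xi(0)$ to $\gamma'(a)$. Then $g^{-1}g'-\xi$ is a periodic function with values in the Lie algebra $\mathfrak p$ of the stabilizer of $0$.

Let $\varepsilon=1/(2m)$ for a large integer $m$, and put $h_j=g(j\varepsilon)\delta_\varepsilon$ for $j\in\Z$. The operator $\mathrm{Ad}(\delta_\varepsilon^{-1})$ multiplies $\xi$ by $1/\varepsilon$ and stays bounded on $\mathfrak p$. Hence the path $a\mapsto h_j^{-1}g((j+a)\varepsilon)\delta_\varepsilon$ starts at the identity and has logarithmic derivative $\xi$, up to an error of order $\varepsilon$. It follows that, for each fixed $l\in\Z$,
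\begin{equation}\label{e:limit}
h_j^{-1}h_{j+l}\longrightarrow\tau^l\quad\text{as }m\to\infty,\text{ uniformly in }j.
\end{equation}

\emph{Step 3: the reflections.} For even $j$ let $v_j=h_jn_0$. For odd $j$ let $v_j$ be a non-zero vector orthogonal to $v_{j-1}$ and $v_{j+1}$. The only point of $\PP$ orthogonal to $\tau n_0$ and $\tau^{-1}n_0$ is $[n_0]$. So \eqref{e:limit} gives $h_j^{-1}[v_{j+l}]\to\tau^l[n_0]$, uniformly in $j$. In particular, for large $m$ all the $v_j$ are positive. The reflections $r_j$ in these vectors satisfy
\[
r_jr_{j+1}=r_{j+1}r_j,\qquad b\,r_jb^{-1}=r_{j+2m}.
\]

Let $\Theta$ be the graph with vertex set $F\times\Z$ modulo $(fb,j)\sim(f,j+2m)$, in which $(f,j)$ is joined to $(f,j+1)$. It is a disjoint union of lines, one for each lift of the knot. Sending $(f,j)$ to $fr_jf^{-1}$ defines a homomorphism
\[
\widehat F=W(\Theta)\rtimes F\longrightarrow PU(1,2).
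\]
The group $\widehat F$ is the fundamental group of the closed $2$-orbifold obtained from $\Sigma$ by dividing its boundary into $2m$ mirrors meeting at right angles. This orbifold has negative Euler characteristic, so it is finitely covered by a closed orientable hyperbolic surface. All the assertions will therefore follow once we check the hypotheses of Lemma \ref{l:pp}, with $R=F$.

\emph{Step 4: ping-pong.} Our model is the line in $\mathcal H$ with vertices $(l,0)$, $l\in\Z$. It has no tangent edges. By Lemma \ref{l:sep}, $c(\overline U_{c'})\subset U_c$ for each of its admissible pairs. Let $c^0$ be the vertex $0$ and let $c^1$ be the edge from $0$ to $(1,0)$. For $i=0,1$ we have $B_{c^i}\subset D_2$, so $c^i$ maps the complement of $D_2$ to a compact subset of $U_{c^i}$.

For a vertex $x=(f,j)$ of $\Theta$ put $h_x=fh_j$. A cell $c$ of $\Theta$ is either such a vertex $x$ or the edge from $x$ to $(f,j+1)$. Accordingly, let $i=0$ or $i=1$, and define $U_c=h_x(U_{c^i})$. By Step 3, $h_x^{-1}c\,h_x\to c^i$ uniformly. For large $m$, then, $c$ maps the complement of $h_xD_2$ into the $h_x$-image of a fixed compact subset of $U_{c^i}$.

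In an $F$-invariant Riemannian metric on $\Omega_0$, the set $h_xD_2$ contains $f\gamma(j\varepsilon)$ and has diameter at most a constant times $\varepsilon$. For large $m$ it misses $O$, which gives (a).

Now let $(c,c')$ be admissible, with initial vertices $x,x'$. If $h_xD_2$ and $h_{x'}D_2$ are disjoint, we have just seen that $h_x^{-1}c(U_{c'})$ lies in a fixed compact subset of $U_{c^i}$. Suppose they meet. The knot is compact and embedded, so for large $m$ we have $x'=(f,j+l)$, with $|l|$ bounded independently of $m$. This leaves finitely many configurations. By \eqref{e:limit}, after applying $h_x^{-1}$ each of them converges uniformly to an admissible pair of the model. So for large $m$, the set $h_x^{-1}c(U_{c'})$ again lies in a fixed compact subset of $U_{c^i}$. This proves (b), and (c) with $l=1$.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

We first record that $G$ is contained in an arithmetic group. Consider the lattice
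\[
M=\tfrac12\Z[\omega]\oplus\sqrt2\,\Z[\omega]\oplus\Z[\omega]\subset\C^3 .
\]
It contains $e_1$ and all the $n_x$, and $2\langle v,v'\rangle\in\Z[\omega]$ for $v,v'\in M$. So the reflections $s_x$ preserve $M$, and so does $T$. The stabilizer of $M$ in $U(1,2)$ is an arithmetic lattice defined by a Hermitian form over $\mathbb Q(\sqrt{-3})$.

\subsection*{Proof of Theorem \ref{t:main}}
Let $\lambda:G\to\Z$ be the homomorphism with $\lambda(W)=0$ and $\lambda(T)=1$. By Theorems \ref{t:fiber} and \ref{t:open}, for large $N$ the group
\[
F=\ker\bigl(N\mu+\lambda:G_0\to\Z\bigr)
\]
is free of finite rank. It is an infinite normal subgroup of $G_0$, so $\LCG(F)=\LCG(G)$. In particular $F$ is non-elementary, and by Proposition \ref{p:G}(4) it preserves the component $\Omega_0$ of $\Omega(F)$.

The homomorphism $N\mu+\lambda$ takes the value $l$ on every conjugate of $T^l$. Thus no such conjugate with $l\neq0$ lies in $F$. By Proposition \ref{p:G}(2), every non-trivial element of $F$ is loxodromic.

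If $F$ were geometrically finite, it would act cocompactly on the convex hull of its limit set. The discrete group $G_0$ preserves this hull, so $F$ would have finite index in $G_0$. But $G_0/F\cong\Z$. Hence $F$ is geometrically infinite.

Now let $\widehat F$ be given by Proposition \ref{p:necklace}, and let $S\subset\widehat F$ be a closed orientable surface group of finite index. By parts (2) and (3) of that proposition, $\Omega(S)\neq\emptyset$ and every non-trivial element of $S$ is loxodromic. If $S$ were geometrically finite, its orbits would be quasi-isometrically embedded. Finitely generated subgroups of a surface group are undistorted, so the same would hold for $S\cap F$, and hence for $F$. This contradicts the previous paragraph. \qed

\section{The Kulkarni region and the finiteness theorems}\label{s:kul}

In this section we attach a component of the Kulkarni region to each cusp of $K$, and show that the component remembers the cusp.

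For $w\in W\setminus\{1\}$, written as a product of the matrices $s_x$, put $\kappa_w=|\langle we_1,e_1\rangle|$. This is the modulus of the last coordinate of $we_1\in M$. Since $w\infty\neq\infty$, we have $\kappa_w\geq1$. The lattice $M$ is discrete and $w\mapsto w\infty$ is injective, so:
\begin{equation}\label{e:finite}
\text{a subset of $W\setminus\{1\}$ on which $\kappa_w$ and $w\infty\in\mathcal N$ are bounded is finite.}
\end{equation}
Invariance of the Hermitian form gives
\begin{equation}\label{e:kappa}
Q(w\infty,ws_x\infty)=\frac{2}{\kappa_w\kappa_{ws_x}},\qquad
Q(wy,w\infty)\,Q(y,w^{-1}\infty)=\frac1{\kappa_w^2},
\end{equation}
whenever the points involved lie in $\mathcal N$. Let $Z$ be the cylinder $\{|z|=4\}\subset\mathcal N$.

\begin{lemma}\label{l:component}
Let $\Gamma\subset PU(1,2)$ be a discrete group containing $K$, with $Z\subset\Omega(\Gamma)$. Then $\OK(\Gamma)$ has a $T$-invariant component $\mathcal U$ such that every parabolic element of $\Gamma$ preserving $\mathcal U$ fixes $\infty$.
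\end{lemma}

\begin{proof}
Let $n=(16,0,1)$. The points of the sphere orthogonal to $n$ form the circle $\{|z|=4,\ t=0\}$. By Theorem \ref{t:kul}, all the vertical translates of $[n]$ lie in $\OK(\Gamma)$. They lie in one component $\mathcal U$, which is therefore $T$-invariant.

For $[v]\in\mathcal U$ and a negative vector $o$, the formula $\alpha(p)=\langle p,v\rangle/\langle p,o\rangle$ defines a continuous map $\alpha:\LCG(\Gamma)\to\C^*$. Its homotopy class depends neither on $v$ nor on $o$. Call a compact set $Y\subset\LCG(\Gamma)$ \emph{essential} if $\alpha|_Y$ is not null-homotopic. The stabilizer of $\mathcal U$ permutes the essential sets, and sets of small spherical diameter are not essential. The powers of a parabolic element shrink every compact set missing its fixed point. So the fixed point of a parabolic element preserving $\mathcal U$ lies in every essential set. It suffices to find two essential sets which meet only at $\infty$.

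The boundary of $P$ is a $9$-cycle without chords which encloses $13$ triangles. Its preimage in $L$ consists of $13$ helices, each an infinite line, with no edges between them. For such a helix $L'$, let $Y$ be the closure of $W(L')\infty$. It lies in $\LCG(G)=\LCG(K)\subset\LCG(\Gamma)$. By Proposition \ref{p:G}(3) and Lemma \ref{l:sep}, the sets $Y$ of two different helices meet only at $\infty$. We show that each $Y$ is essential.

Take $v=n$ and $o=(-1,0,1)$. Then $\alpha(\infty)=1$ and
\[
\alpha(z,t)=\frac{16-|z|^2+it}{-1-|z|^2+it}.
\]
On $Y\setminus\{\infty\}\subset\{|z|<3\}$, the numerator has positive real part and the denominator has negative real part. So $\alpha$ has a continuous argument there, tending to $0$ as $t\to+\infty$ and to $-2\pi$ as $t\to-\infty$. Suppose that $\alpha$ also had a continuous argument on all of $Y$. Subtracting the two, we obtain a continuous function $\chi:Y\setminus\{\infty\}\to\Z$ with $\chi=0$ for $t\gg0$ and $\chi=1$ for $t\ll0$.

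Call an edge $\{w,w'\}$ of $X(L')$ \emph{odd} if $w,w'\neq1$ and $\chi(w\infty)-\chi(w'\infty)$ is odd. By \eqref{e:kappa} we have $Q(w\infty,w'\infty)\leq2$. So for an odd edge both points lie in a fixed compact part of $Y\setminus\{\infty\}$. By uniform continuity of $\chi$ there, $Q(w\infty,w'\infty)$ is bounded below, and thus $\kappa_w$ and $\kappa_{w'}$ are bounded. By \eqref{e:finite}, there are finitely many odd edges.

Count the pairs formed by a square of $X(L')$ and an odd edge of it. Every edge lies in exactly two squares, so the total is even. A square not containing the vertex $1$ contributes an even number. In the squares containing $1$, the sides away from $1$ form the path
\[
\dots,\ s_j,\ s_js_{j+1},\ s_{j+1},\ \dots,
\]
where the $s_j$ are the consecutive generators of $W(L')$. These elements send $\infty$ to the centers of the cells of $L'$, which run from one end of the helix to the other. So these squares contribute an odd number. This contradiction shows that $Y$ is essential.
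\end{proof}

\subsection*{Proof of Theorem \ref{t:ahlfors}}
The group $K$ is free of rank $25$, and $\Omega(K)=\Omega(G)$. Let $\widehat K$ and $C$ be given by Proposition \ref{p:necklace}, and let $S'\subset\widehat K$ be a closed orientable surface group of finite index. Properties (1) and (2) pass to subgroups of finite index, so it suffices to prove them for $\Gamma=K$ and $\Gamma=\widehat K$.

For $g\in G_0$, the point $g\infty$ is fixed by the parabolic element $T_g=gTg^{-1}\in K$. We claim that
\begin{equation}\label{e:cusps}
\gamma g\infty=g'\infty\ \text{ with }\gamma\in\Gamma,\ g,g'\in G_0\quad\Longrightarrow\quad\mu(g)=\mu(g').
\end{equation}
Indeed, $g'^{-1}\gamma g$ fixes $\infty$, so it conjugates $T$ to a vertical translation. Hence $\gamma T_g\gamma^{-1}$ commutes with $T_{g'}$. If $k$ is the image of $\gamma$ under the retraction onto $K$, then $kT_gk^{-1}$ also commutes with $T_{g'}$. Commuting parabolic elements have the same fixed point, so $kg\infty=g'\infty$. By Proposition \ref{p:G}(1), $g'^{-1}kg\in\langle T\rangle$, which proves \eqref{e:cusps}. Thus $\Gamma$ has infinitely many orbits of parabolic fixed points. This is (2).

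The cylinder $Z$ lies in $\Omega(G)$ and is compact modulo $T$. Since $G$ acts properly discontinuously on $\Omega(G)$, the set $gZ$ can meet $KC$ for only finitely many values of $\mu(g)$. For all other $g\in G_0$ we have $gZ\subset\Omega(\Gamma)$, and Lemma \ref{l:component} applies to $g^{-1}\Gamma g$. It gives a $T_g$-invariant component $\mathcal U_g$ of $\OK(\Gamma)$ such that every parabolic element of $\Gamma$ preserving $\mathcal U_g$ fixes $g\infty$. If $\gamma\,\mathcal U_g=\mathcal U_{g'}$, then $\gamma T_g\gamma^{-1}$ preserves $\mathcal U_{g'}$. So $\gamma g\infty=g'\infty$, and $\mu(g)=\mu(g')$ by \eqref{e:cusps}. This proves (1).

For the last assertion, let $E=\{|z|\geq4\}\subset\Omega_0$. By Lemma \ref{l:pp} the sets $wE$, $w\in W$, are pairwise disjoint. We claim that they form a locally finite family in $\Omega_0$. Suppose that $y_j\in w_jE$ converge to $y\in\Omega_0$, with distinct $w_j\neq1$. The points $w_j^{-1}\infty$ lie in $\{|z|<3\}$, so \eqref{e:kappa} gives
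\[
Q(y_j,w_j\infty)\leq\kappa_{w_j}^{-2}\leq1 .
\]
Hence the points $w_j\infty$ are bounded. They belong to the limit set and $y$ does not, so the $\kappa_{w_j}$ are bounded too. This contradicts \eqref{e:finite}.

The sets $gE$, $g\in G_0$, therefore project to disjoint closed subsets of the connected manifold $\Omega_0/K$, one for each value of $\mu(g)$. Each is homeomorphic to $E/\langle T\rangle$, the product of a torus and a half-line, and has compact frontier. So $\Omega_0/K$ has infinitely many ends. \qed

\end{document}
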